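\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={6.0in,8.6in},centering,letterpaper]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title{Creation and Annihilation of Fronts\\ for Reaction-Diffusion Equations with Weak Noise}
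\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study bistable reaction-diffusion equations on the real line that have a symmetric double-well potential and are forced by weak space-time white noise. On the exponentially long scales on which the noise creates and destroys fronts, we show that solutions in thermal equilibrium converge to the continuum Glauber process, whose domain walls are annihilating Brownian motions that are created in pairs. We also obtain the sharp asymptotics of the spectral gap, including the prefactor. This is an Eyring--Kramers law in infinite volume.

The proof imposes the phase condition of stochastic stability theory at every point of the line at once. The resulting phase field has a linear drift, up to an error that we control by local Poincar\'e inequalities. No individual front is ever tracked.
\end{abstract}

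\section{Introduction}
\label{sec:int}

This paper determines the long-time fate of the fronts in a class of weakly forced bistable equations. The basic example is
\begin{equation}
\label{eq:int:ac}
dU=\big[U_{xx}+U-U^3\big]\,dt+\sigma\,dW_t,\qquad x\in\R,
\end{equation}
in which $W$ is a cylindrical Wiener process on $L^2(\R)$ and $0<\sigma\ll1$. Up to an affine change of variables, this is the Nagumo equation with detuning $a=\frac12$. For $\sigma=0$ it has the spectrally stable fronts $\pm\tanh(x/\sqrt2)$.

A stochastic stability theorem follows such a wave until the perturbation around it first becomes large. That moment arrives with probability one, and the theorem says nothing about later times. We describe the solution on the much longer scales on which new fronts appear and old ones are lost. On these scales \eqref{eq:int:ac} converges to an explicit Markov field with values in $\{\pm1\}$. In addition, its spectral gap on the whole line satisfies
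\begin{equation}
\label{eq:int:gap}
\gamma_\sigma=\big(1+o(1)\big)\,\frac{48}{\pi}\,\exp\Big(-\frac{8\sqrt2}{3\sigma^2}\Big),\qquad\sigma\downarrow0 .
\end{equation}

\paragraph{Phase tracking}
Hamster and Hupkes \cite{HH19} showed that spectrally stable traveling waves survive weak multiplicative noise for times of order $\sigma^{-2}$. They locate the wave by keeping the perturbation orthogonal to the adjoint eigenfunction. The time range was later extended to be exponentially long \cite{HH20,Mac23}, and planar waves are treated in \cite{BH25}. For \eqref{eq:int:ac}, Funaki \cite{Fu95} and Brassesco, De Masi and Presutti \cite{BDP95} proved that a single front moves diffusively. A recent result of this type for fronts in population genetics can be found in \cite{EFHP26}. All these works concern one wave, during a period in which it keeps its identity.

\paragraph{Many fronts}
At equilibrium, \eqref{eq:int:ac} contains an exponentially small density of fronts, which can be computed with a transfer operator \cite{SSF72}. The Gibbs measure on long intervals was analyzed by Otto, Weber and Westdickenberg \cite{OWW14}. Bertini, Butt\`a and Di Ges\`u \cite{BBD25} showed that its fronts form a Poisson process in the limit.

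The expected dynamics is that of a gas of diffusing particles, which annihilate when they meet and are replenished by the nucleation of pairs. This picture was developed by B\"uttiker and Christen \cite{BC95}, by Habib and Lythe \cite{HL00} and by Fatkullin and Vanden-Eijnden \cite{FV,FKV10}, using formal asymptotics and simulations. The closest rigorous result that we know is the thesis of S. Weber \cite{We14}. It obtains annihilating Brownian motions for finitely many fronts, in a regime where no new fronts are created. To our knowledge the regime with nucleation has not been treated before.

\paragraph{Relaxation rates}
On a fixed bounded domain the metastability of \eqref{eq:int:ac} is well understood. The exponential order of the transition times goes back to \cite{FJ82}. Sharp prefactors were found in \cite{BG13,Ba15}, and the sharp spectral gap in \cite{BD21}. These results expand the energy around a saddle point. On the line the relevant saddle is a pair of infinitely distant fronts, and infinitely many transitions are in progress at any time.

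\paragraph{Phase field approach}
The main obstacle is that a front must be followed for a time of order $\exp(2E_*/\e)$, where $E_*$ is its energy and $\e=\sigma^2/2$. Over such a period it is hit by many fluctuations of order one. We therefore do not try to follow it.

Instead we evaluate the phase condition of \cite{HH19} at every position $x$ and record its sign. This gives a field $s_x$ that is a local function of the solution. Writing $\cL$ for the Markov generator, we prove that
\begin{equation}
\label{eq:int:lin}
\cL s_x=D\,(\partial_x^2-m^2)\,s_x+\text{remainder}.
\end{equation}
Here $D$ is the diffusion constant of one front and $m$ is the inverse correlation length. The remainder is small in the norm that is dual to the Dirichlet form. Identities of this kind are familiar from Varadhan's method for non-gradient particle systems \cite{Va93}.

Two observations make \eqref{eq:int:lin} accessible. First, the operator $\partial_x^2-m^2$ annihilates the mean of $s_x$ in a long window, up to a negligible error and for \emph{any} boundary values. The effect of nucleation is hence captured without an analysis of the nucleation event. Second, there is no energy barrier in a window that has one endpoint in a well. Atypical configurations can hence be discarded using only logarithmic estimates.

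Since $s_x^2\approx1$, the linear relation \eqref{eq:int:lin} determines all correlation functions. A conditional version of it, combined with a martingale decomposition in the spirit of Lu and Yau \cite{LY93}, gives the spectral gap.

\paragraph{Outlook}
Our arguments use reversibility and the symmetry of the potential. The noise is therefore additive and the deterministic wavespeed is zero, so the results complement those of \cite{HH19} and do not contain them. The initial data may have any macroscopic pattern, but must carry equilibrium fluctuations on the microscopic scale. Deterministic initial data are not covered by the scaling limit. It would also be interesting to treat potentials with an exponentially small tilt, for which the fronts drift as well as diffuse.

\paragraph{Organization}
The results are stated in \S\ref{sec:mr}. Estimates for the equilibrium measure are collected in \S\ref{sec:prlm}, and are used in \S\ref{sec:loc} to prove a Poincar\'e inequality on long windows. The precise form of \eqref{eq:int:lin} is established in \S\ref{sec:ph}. We deduce the scaling limit in \S\ref{sec:lim} and the spectral gap in \S\ref{sec:gap}.

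\section{Main results}
\label{sec:mr}

Our results concern the SPDE
\begin{equation}
\label{eq:mr:spde}
dU=\big[U_{xx}-V'(U)\big]\,dt+\sigma\,dW_t,\qquad x\in\R,\quad t\ge0 .
\end{equation}
Throughout we write $\e=\sigma^2/2$. The norm and inner product of $L^2(\R)$ are denoted by $\norm\cdot$ and $\ip\cdot\cdot$, and the norm of $L^2(a,b)$ by $\norm\cdot_{a,b}$.

\subsection{Deterministic setup}

We impose a single condition.
\begin{itemize}
\item[(HV)] The potential $V$ is an even polynomial with $V(\pm1)=0$, $V''(1)>0$ and $V(z)>0$ for $z\ne\pm1$. In addition, $V''\ge-1$.
\end{itemize}
The last requirement is a normalization that can be achieved by rescaling space and time. Equation \eqref{eq:int:ac} corresponds to $V(z)=\frac14(1-z^2)^2$.

The front $\Phi$ is the odd solution of $\Phi'=\sqrt{2V(\Phi)}$. Its energy is
\[
E_*=\norm{\Phi'}^2=\int_{-1}^1\sqrt{2V(z)}\,dz .
\]
The linearization $\cL_{\rm tw}=\partial_x^2-V''(\Phi)$ has the positive kernel element $\Phi'$ and essential spectrum $(-\infty,-V''(1)]$. Zero is hence a simple and isolated top eigenvalue, so there is $c>0$ with
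\begin{equation}
\label{eq:mr:coerc}
\norm{h'}^2+\ip{V''(\Phi)h}{h}+\ip h{\Phi'}^2\ge c\norm h^2,\qquad h\in H^1(\R).
\end{equation}
We introduce the notation
\[
\cH_{a,b}(u)=\int_a^b\big[\tfrac12u_x^2+V(u)\big]dx,\qquad
d(y,z)=\Big|\int_y^z\sqrt{2V}\Big|,\qquad d_*(z)=\min_\pm d(\pm1,z).
\]
Note that $\cH_{a,b}(u)\ge d(u(a),u(b))$ and $d_*(0)=E_*/2$.

\subsection{Stochastic setup}

Let $\lambda_0<\lambda_1<\ldots$ be the eigenvalues of the operator
\[
H=-\tfrac\e2\,\partial_z^2+\e^{-1}V(z),
\]
with normalized eigenfunctions $\phi_0,\phi_1,\ldots$. Here $\phi_0$ is even and positive, while $\phi_1$ is odd and positive on $(0,\infty)$. Our three basic scales are
\begin{equation}
m=\lambda_1-\lambda_0,\qquad D=\e/E_*,\qquad\Lambda=Dm^2 .
\end{equation}
By the results of Simon \cite{Si83,Si84}, as $\e\downarrow0$ we have
\begin{equation}
\label{eq:mr:simon}
\lambda_0=O(1),\qquad\liminf(\lambda_2-\lambda_0)>0,\qquad\e\log m\to-E_*,\qquad\e\log\phi_0\to-d_*,
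\end{equation}
where the last limit is locally uniform.

Write $K_x(y,z)$ for the kernel of $e^{-x(H-\lambda_0)}$. The Gibbs measure $\mu$ is the law on $C(\R)$ of the stationary Markov process with one-point density $\phi_0^2$ and transition density $K_x(y,z)\phi_0(z)/\phi_0(y)$. It is invariant under translations, under reflections and under $u\mapsto-u$. Given the values of $u$ outside $(a,b)$, with $u(a)=y$ and $u(b)=z$, the law of $u$ on $[a,b]$ is
\[
\mu_{a,b}^{y,z}(du)\ \propto\ \exp\Big(-\e^{-1}\int_a^bV(u)\Big)\,\mathcal B_{a,b}^{y,z}(du).
\]
Here $\mathcal B_{a,b}^{y,z}$ is the Brownian bridge with variance $\e$ per unit length.

A cylinder function is a map $G(u)=g(\ip u{h_1},\ldots,\ip u{h_k})$ with $g\in C_b^\infty$ and $h_i\in C_c^\infty(\R)$. For such functions we write $\nabla G=\sum_i(\partial_ig)h_i$ and
\[
\cL G=\e\sum_{i,j}\partial_i\partial_jg\,\ip{h_i}{h_j}+\sum_i\partial_ig\,\big[\ip u{h_i''}-\ip{V'(u)}{h_i}\big].
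\]
We use the following known facts. Equation \eqref{eq:mr:spde} is well-posed in the space of continuous functions of subexponential growth, and $\mu$ is reversible \cite{Iw87}. The generator of its semigroup $P_t$ on $L^2(\mu)$ is the closure of $\cL$ \cite{KR07}, and
\[
-\int F\,\cL G\,d\mu=\e\int\ip{\nabla F}{\nabla G}\,d\mu .
\]
Similarly, $\mu_{a,b}^{y,z}$ is reversible for \eqref{eq:mr:spde} on $[a,b]$ with boundary values $y$ and $z$. The Dirichlet form is then the integral of $\e\norm{\nabla G}_{a,b}^2$; see \cite{Fu83}.

We now define the phase field. Since $\cL_{\rm tw}$ is self-adjoint and $\ip\Phi{\Phi'}=0$, the phase condition of \cite{HH19} places a front at $x$ when $\ip u{\Phi'(\cdot-x)}=0$. To make this condition local, we write
\[
n=\lceil\e^{-2}\rceil
\]
and let $\psi$ be the product of $\Phi'$ with a smooth even cut-off. The cut-off takes values in $[0,1]$, equals one on $[1-n,n-1]$, is supported in $(-n,n)$ and has derivatives that are bounded independently of $n$. Let $\chi$ be the odd function with $\chi'(z)=\frac{35}{16}(1-z^2)_+^3$, so that $\chi(z)=\sign z$ for $|z|\ge1$. We set
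\begin{equation}
\label{eq:mr:phase}
Z_x(u)=\e^{-1/2}\ip u{\psi(\cdot-x)},\qquad s_x(u)=\chi\big(Z_x(u)\big).
\end{equation}

\subsection{Front dynamics}

We first describe the limit. Fix a measurable function $S_0:\R\to\{\pm1\}$ and points $(t_i,x_i)\in[0,\infty)\times\R$ for $1\le i\le k$. From these points, run coalescing Brownian motions backwards in time. Each has generator $\partial_x^2$ and is killed at rate one. A path that is killed receives an independent uniform sign, while a path that reaches time zero at $y$ receives the sign $S_0(y)$. We define $S(t_i,x_i)$ to be the sign of the path from $(t_i,x_i)$.

We call $S$ the continuum Glauber process. It is the two-color continuum noisy voter model of Fontes, Isopi, Newman and Ravishankar \cite{FINR06}, which is the low-temperature scaling limit of the kinetic Ising chain \cite{Gl63}.

Only paths that carry an odd number of the points $(t_i,x_i)$ affect the product of the signs. These paths form a system of annihilating Brownian motions, whose set of positions at time $t$ we denote by $\cA_t$. It follows that the expectation of $\prod_iS(t_i,x_i)$ equals
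\begin{equation}
\label{eq:mr:dual}
\cQ(S_0)=\mathbf E\Big[\exp\Big(-\int_0^\infty|\cA_t|\,dt\Big)\prod_{y\in\cA_0}S_0(y)\Big].
\end{equation}
We use this formula to define $\cQ$ on the unit ball $\mathcal M$ of $L^\infty(\R)$, which we equip with the weak-$*$ topology. Finally, the telegraph process is the stationary $\{\pm1\}$-valued process on $\R$ that changes sign at the points of a Poisson process with intensity $\frac12$.

Our first main result concerns the rescaled fields
\[
U_\sigma(t,x)=U(t/\Lambda,x/m),\qquad S_\sigma(t,x)=s_{x/m}\big(U(t/\Lambda)\big).
\]

\begin{thm}[see \S\ref{sec:lim}]
\label{thm:lim}
Suppose that (HV) holds and let $U$ solve \eqref{eq:mr:spde}, with $U(0)$ distributed according to $\mu$. Then the following statements hold as $\sigma\downarrow0$.
\begin{itemize}
\item[(i)] For every finite collection of points $(t_i,x_i)\in[0,\infty)\times\R$ we have
\[
\E\,\Big|\,\E\Big[\prod_iU_\sigma(t_i,x_i)\,\Big|\,U(0)\Big]-\cQ\big(\sign U_\sigma(0,\cdot)\big)\Big|\to0 .
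\]
\item[(ii)] The finite-dimensional distributions of $U_\sigma$ converge to those of the continuum Glauber process $S$ for which $S_0$ is an independent telegraph process.
\item[(iii)] The process $S_\sigma$ converges in law in $C([0,\infty);\mathcal M)$ to a continuous version of $S$.
\end{itemize}
\end{thm}

Item (i) allows us to prescribe the initial pattern, for example a single front.

\begin{cor}[see \S\ref{sec:lim}]
\label{cor:pattern}
Consider the setting of Theorem \ref{thm:lim}. Pick a measurable $S_0:\R\to\{\pm1\}$ and write $\Omega_L$ for the event $\int_{-L}^L|\sign U_\sigma(0,x)-S_0(x)|\,dx<1/L$. If all $t_i>0$, then
\[
\lim_{L\to\infty}\ \limsup_{\sigma\downarrow0}\ \Big|\,\E\Big[\prod_iU_\sigma(t_i,x_i)\,\Big|\,\Omega_L\Big]-\cQ(S_0)\Big|=0 .
\]
\end{cor}

Our second main result concerns the spectral gap
\[
\gamma_\sigma=\inf_G\ \frac{\e\int\norm{\nabla G}^2\,d\mu}{\Var_\mu G},
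\]
where the infimum runs over the non-constant cylinder functions. It is the best constant in the bound $\Var_\mu(P_tG)\le e^{-2\gamma_\sigma t}\Var_\mu G$.

\begin{thm}[see \S\ref{sec:gap}]
\label{thm:gap}
Suppose that (HV) holds. Then as $\sigma\downarrow0$ we have
\[
\gamma_\sigma=\big(1+o(1)\big)\,\frac{\sigma^2}{2E_*}\,(\lambda_1-\lambda_0)^2 .
\]
\end{thm}

\subsection{Interpretation}

\paragraph{The quartic potential}
For \eqref{eq:int:ac} we have $E_*=2\sqrt2/3$. The classical formula for the tunnel splitting \cite{Ha80} reads
\[
m^2=\big(1+o(1)\big)\,\frac{48E_*}{\pi\e}\,e^{-2E_*/\e},
\]
so Theorem \ref{thm:gap} gives \eqref{eq:int:gap}. The activation energy is that of two fronts and the prefactor does not depend on $\sigma$.

\paragraph{The lifetime of a wave}
Taking $S_0(x)=\sign x$ in Corollary \ref{cor:pattern}, we find that the mean profile of a single front converges to
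\[
e^{-t}\,\mathrm{erf}\big(x/(2\sqrt t)\big).
\]
The second factor is the diffusive wandering of the phase. The first factor is the loss of the wave through nucleation in the surrounding medium.

\paragraph{Correlations}
The telegraph process has covariance $e^{-|x-y|}$. Theorem \ref{thm:lim} hence yields
\begin{equation}
\label{eq:mr:erfc}
\E\big[U_\sigma(0,0)\,U_\sigma(t,0)\big]\to e^{-t}\int_\R\frac{e^{-y^2/(4t)}}{\sqrt{4\pi t}}\,e^{-|y|}\,dy=\mathrm{erfc}(\sqrt t).
\end{equation}
This implies the upper bound in Theorem \ref{thm:gap}. The lower bound does not follow from the scaling limit, since it must also exclude slow modes that are invisible on the macroscopic scale.

\section{Preliminary estimates}
\label{sec:prlm}

From now on (HV) is assumed and all statements are made for sufficiently small $\e$. The constants $c,C>0$ do not depend on $\e$. A quantity is \emph{negligible} if it is $O(e^{-N/\e})$ for every $N$, uniformly in its other arguments. We write $\E$ for the expectation under $\mu$ and $\cF_a=\sigma(u(x):x\le a)$, together with $\E_a=\E[\,\cdot\,|\cF_a]$.

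\subsection{Bounds on the transfer kernel}

\begin{lem}
\label{lem:down}
There is $R_0$ such that $\mu_{0,2}^{y,z}\big(\max_{[1/2,3/2]}|u|>R\big)\le e^{-cR^2/\e}$ for all $R\ge R_0$ and all $y,z\in\R$.
\end{lem}
\begin{proof}
Let $U$ be the stationary solution on $[0,2]$ with these boundary values. Let $Y$ solve $dY=Y_{xx}dt+\sigma dW$ with zero initial and boundary values, and write $Y^*$ for the maximum of $|Y|$ up to time one. The difference $w=U-Y$ solves $w_t=w_{xx}-V'(w+Y)$. Since $V$ has degree at least four, the function
\[
Y^*+C\big[1+t^{-1/2}+x^{-1}+(2-x)^{-1}\big]
\]
is a supersolution for large $C$, and its negative is a subsolution. Hence $|U(1,x)|\le2Y^*+C$ on $[\frac12,\frac32]$. The claim follows because $Y^*/\sigma$ has a Gaussian tail.
\end{proof}

By conditioning, Lemma \ref{lem:down} applies to every unit interval that has distance at least $\frac12$ from the points where $u$ is prescribed.

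Together with \eqref{eq:mr:simon}, it allows us to apply Schilder's theorem and Varadhan's lemma on any fixed interval $[a,b]$. For a closed set $F\subset C[a,b]$ and a compact set $J\subset\R$, this gives
\begin{align}
\limsup\e\log\mu(F)&\le-\inf_{u\in F}\big[d_*(u(a))+\cH_{a,b}(u)+d_*(u(b))\big],\label{eq:ldp}\\
\limsup\e\log\sup_{y\in J}\mu\big(F\,|\,u(a)=y\big)&\le-\inf_{u\in F,\ u(a)\in J}\big[\cH_{a,b}(u)+d_*(u(b))-d_*(u(a))\big].\label{eq:ldp:cond}
\end{align}
For fixed $x>0$ we also have the locally uniform limit
\begin{equation}
\label{eq:ldp:kernel}
-\e\log K_x(y,z)\to A_x(y,z):=\min\{\cH_{0,x}(u):u(0)=y,\ u(x)=z\}.
\end{equation}

To treat long intervals, we introduce
\[
q_x(y,z)=\frac{K_x(y,z)}{\phi_0(y)\phi_0(z)},\qquad r=\frac{\phi_1}{\phi_0}.
\]
Thus $q_x$ is the transition density relative to the stationary law. The function $r$ is odd, and it is increasing since $\phi_0^2r'(z)=\frac{2m}\e\int_z^\infty\phi_0\phi_1$. We have $\E\,r(u(0))^2=1$, and $e^{mx}r(u(x))$ is an $(\cF_x)$-martingale. In particular,
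\begin{equation}
\label{eq:r:incr}
\E\big[r(u(x))-r(u(0))\big]^2=2\big(1-e^{-m|x|}\big)\le2m|x|.
\end{equation}

\begin{lem}
\label{lem:kernel}
The following properties hold uniformly in $y,z\in\R$.
\begin{itemize}
\item[(i)] For $x\ge3$ we have $e^{-C/\e}\le q_x(y,z)\le e^{C/\e}$.
\item[(ii)] For $x\ge\e^{-3/2}$, the difference $q_x(y,z)-1-e^{-mx}r(y)r(z)$ and its first two $x$-derivatives are negligible. Moreover, $q_x(y,z)\le3$.
\item[(iii)] We have $r^2\le1+2mn$ and $\E[r(u(0))-\sign u(0)]^2\le4mn$. For $z>0$ we have
\begin{equation}
\label{eq:r:low}
\big(1-r(z)\big)_+\ \mu\big(0<u(0)\le z\big)\le2mn .
\end{equation}
In particular, $r\to1$ uniformly on $[\frac12,\infty)$.
\end{itemize}
\end{lem}
\begin{proof}
Write $q_3$ as a threefold composition of $q_1$. By Lemma \ref{lem:down}, restricting the two intermediate points to $[-R_0,R_0]$ retains at least half of the integral. It also retains at least half of each of the two outer transition probabilities. On $[-R_0,R_0]^2$ we have $|\log q_1|\le C/\e$ by \eqref{eq:mr:simon} and \eqref{eq:ldp:kernel}. This proves (i) for $x=3$, and $q_x$ is an average of $q_3$ for $x>3$.

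The difference in (ii) equals $\sum_{i\ge2}e^{-(\lambda_i-\lambda_0)x}\frac{\phi_i(y)\phi_i(z)}{\phi_0(y)\phi_0(z)}$. By \eqref{eq:mr:simon} and Cauchy--Schwarz, this sum and its first two derivatives are bounded by $Ce^{-cx}\sup q_3$, which is negligible.

The inequality $q_n(z,-z)\ge0$ now gives $r^2\le1+2mn$, and hence $q_x\le3$. Since $\E r^2=1$, we obtain $\E(1-r^2)_+=\E(r^2-1)_+\le2mn$. The second bound in (iii) follows from $(1-|r|)^2\le|1-r^2|$, and \eqref{eq:r:low} follows from the monotonicity of $r$. The last claim holds because $2d_*(\frac12)<E_*$.
\end{proof}

\subsection{Bounds near the wells}

For small $\beta>0$ we write $\cW_\pm=\{z:d(\pm1,z)\le\beta\}$ and $\cW=\cW_+\cup\cW_-$.

\begin{lem}
\label{lem:wells}
For every small $\beta>0$ there is $c>0$ with the following properties.
\begin{itemize}
\item[(i)] Given any value $u(0)\in\cW_+$, with probability at least $1-e^{-c/\e}$ we have $u(1)\in\cW_+$ and $d(1,u)\le2\beta$ on $[0,1]$.
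\item[(ii)] For $k\ge n$ we have $\mu\big(u(1),\ldots,u(k)\notin\cW\,\big|\,\cF_0\big)\le e^{-c\sqrt\e\,k}$.
\end{itemize}
\end{lem}
\begin{proof}
For (i) we use \eqref{eq:ldp:cond}. If $d(1,u)$ reaches $2\beta$, then $\cH_{0,1}(u)+d_*(u(1))\ge3\beta$, so the rate is at least $2\beta$. If this does not happen but $d(1,u(1))\ge\beta$, then the rate is at least $\cH_{0,1}(u)$. This is bounded away from zero, because $u(1)$ is bounded away from $\pm1$.

For (ii), note that $\mu(u(0)\notin\cW)\le e^{-\beta/\e}$. Inspect only the multiples of $\lceil\e^{-3/2}\rceil$ and use $q_x\le3$ at each step.
\end{proof}

The next result states that a value $z$ is not much easier to reach from $\cW_+$ over a long distance than over a fixed one.

\begin{lem}
\label{lem:compare}
For every $\kappa>0$ there are an integer $M$ and $\beta>0$ such that
\[
K_k(y,z)\le k\,e^{\kappa/\e}K_M(w,z)\qquad\text{for all }k\ge M,\quad y,w\in\cW_+,\quad z\in\R .
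\]
\end{lem}
\begin{proof}
It suffices to obtain a fixed multiple of $\kappa$ in the exponent. Write $R=R_0$. For $k\ge2$, Lemma \ref{lem:down} gives
\begin{equation}
\label{eq:firststep}
K_k(y,z)\le2\int_{-R}^RK_1(y,w)K_{k-1}(w,z)\,dw .
\end{equation}
By \eqref{eq:ldp:kernel} and the continuity of $A_1$, it follows that
\begin{equation}
\label{eq:harnack}
\e\log\big[K_k(y,z)/K_k(1,z)\big]\to0\qquad\text{as }(y,\e)\to(1,0),
\end{equation}
uniformly in $k\ge2$ and $z\in\R$. We may hence assume $y=w=1$. Applying \eqref{eq:firststep} at the other endpoint and increasing $M$ by one, we may also assume $|z|\le R$.

As $M\to\infty$, the function $A_M(1,\cdot)$ decreases to $d(1,\cdot)$, uniformly on $[-R,R]$ by Dini's theorem. For large $M$ we thus have $K_M(1,z)\ge e^{-(d(1,z)+\kappa)/\e}$.

For the upper bound, \eqref{eq:harnack} and $K_n(1,1)\ge\phi_0(1)^2$ give
\[
K_{k+n}(1,z)\ge\int_{1-\e}^{1+\e}K_n(1,y)K_k(y,z)\,dy\ge e^{-o(1/\e)}K_k(1,z).
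\]
Hence $K_k(1,z)\le e^{-(d_*(z)-o(1))/\e}q_{k+n}(1,z)$. Pick $\eta>0$ such that $d(1,z)\le d_*(z)+\kappa$ for $z\ge-\eta$. For these $z$ the bound $q_{k+n}\le3$ suffices. For $-R\le z\le-\eta$, Lemma \ref{lem:kernel} shows that, up to a negligible term,
\[
q_{k+n}(1,z)\le m(k+n)+\big(1-r(1)\big)_++\big(1-r(|z|)\big)_+\le k\exp\Big(\frac{2\min_{[0,|z|]}d_*-E_*+o(1)}\e\Big).
\]
The proof is completed by the identity $d_*(z)+E_*-2\min_{[0,|z|]}d_*=d(1,z)$, which holds for all $z<0$.
\end{proof}

\section{Local relaxation}
\label{sec:loc}

In this section we show that a window has no energy barrier if one of its two boundary values lies in a well. The other boundary value is arbitrary.

\begin{prop}
\label{prp:poinc}
For every $\kappa>0$ there are $\beta,c>0$ such that the following holds. If $\ell\ge n$ is an integer and at least one of $y,z\in\R$ lies in $\cW$, then $\pi=\mu_{0,\ell}^{y,z}$ satisfies
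\[
\Var_\pi G\le\ell^2\exp\big(\kappa/\e+\ell e^{-c/\e}\big)\,\E_\pi\norm{\nabla G}_{0,\ell}^2
\]
for all cylinder functions $G$.
\end{prop}

We first treat windows of fixed length, starting with the deterministic flow.

\begin{lem}
\label{lem:det}
Fix $M,\eta>0$. There are $T,\beta>0$ such that any two solutions of $u_t=u_{xx}-V'(u)$ on $[0,M]$ that share the boundary values $y\in\cW_+$ and $z\in\R$ have $L^2$-distance at most $\eta$ at time $T$.
\end{lem}
\begin{proof}
Let $u_*$ minimize $\cH_{0,M}$ with these boundary values. It is a steady state. Comparison with $\pm C[1+(M-x)^{-1}]$ shows that it is bounded on compact subsets of $[0,M)$, uniformly in $y$ and $z$.

Since $V''(z)\ge cz^2-C$, we have $[V'(v+w)-V'(v)]/w\ge cw^2-C$ for all $v$ and all $w\ne0$. There is hence a constant $C_0$ such that every solution lies between $u_*\pm C_0$ at time one, and such that these two functions are a supersolution and a subsolution. It suffices to show that the solutions starting from them converge to $u_*$, uniformly as $t\to\infty$ and $y\to1$. The two cases are identical, so let $u_*+w$ be the solution that starts from $u_*+C_0$. The function $w$ takes values in $[0,C_0]$ and decreases in time. Since $w_t\le w_{xx}+w$, it also satisfies $w(t,x)\le C(M-x)$ for $t\ge1$.

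Consider sequences $T_j\to\infty$, $y_j\to1$ and $z_j\in\R$, with associated functions $u_{*,j}$ and $w_j$. By monotonicity there are $t_j\in[1,T_j]$ with $\norm{\partial_tw_j(t_j)}_{L^1}\to0$. Along a subsequence, both $u_{*,j}$ and $u_{*,j}+w_j(t_j)$ then converge in $C^1_{\rm loc}[0,M)$ to solutions of
\[
u''=V'(u),\qquad u(0)=1 .
\]
A solution with $u'(0)=p\neq0$ satisfies $(u')^2=2V(u)+p^2$ and is strictly monotone. Its limit $z\in[-\infty,\infty]$ at $x=M$ satisfies $\sign(z-1)=\sign p$ and
\[
M=\Big|\int_1^z(2V+p^2)^{-1/2}\Big| .
\]
For $p=0$ we have $u\equiv1$. The limit $z$ hence determines $p$. Our two solutions differ by at most $C(M-x)$, so they coincide. Dominated convergence now gives $\norm{w_j(T_j)}_{0,M}\le\norm{w_j(t_j)}_{0,M}\to0$.
\end{proof}

\begin{lem}
\label{lem:block}
Fix $M,\kappa>0$. There is $\beta>0$ such that for all $y\in\cW_+$ and $z\in\R$, the measure $\pi=\mu_{0,M}^{y,z}$ satisfies $\Var_\pi G\le e^{\kappa/\e}\,\E_\pi\norm{\nabla G}_{0,M}^2$.
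\end{lem}
\begin{proof}
Pick $\eta$ with $8\eta^2<\kappa$ and apply Lemma \ref{lem:det}. Let $U_1$ and $U_2$ solve \eqref{eq:mr:spde} on $[0,M]$ with the same noise and boundary values, but with arbitrary initial data. Define $Y^*$ as in Lemma \ref{lem:down}, now on $[0,T]\times[0,M]$. Since $V''\ge-1$, the maximum principle shows that each solution stays within $2e^{2T}Y^*$ of its deterministic counterpart. With probability at least $\frac12$ we hence have $\norm{U_2(T)-U_1(T)}_{0,M}\le2\eta$.

On this event we couple the solutions by a change of measure, as in \cite{Wa13}. For $T\le t<T+1$, add the drift $-(U_2-U_1)/(T+1-t)$ to the equation for $U_2$. An energy estimate gives $\norm{U_2-U_1}_{0,M}\le2e\eta(T+1-t)$. The solutions therefore meet at time $T+1$, and the extra drift has norm at most $2e\eta$. By Girsanov's theorem, the relative entropy between the two original conditional laws at time $T+1$ is at most $8\eta^2/\e$.

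Two laws with relative entropy $h$ have total variation distance at most $1-\frac12e^{-h}$, by the Bretagnolle--Huber inequality. The transition operator over time $T+1$ thus contracts the oscillation of bounded functions by the factor $1-\frac14e^{-8\eta^2/\e}$. By the spectral theorem, the spectral gap is at least $[4(T+1)]^{-1}e^{-8\eta^2/\e}$.
\end{proof}

To pass to long windows, we sweep the phase $+1$ through the configuration from left to right. This is a version of the canonical path method \cite{JS89}.

\begin{proof}[Proof of Proposition \ref{prp:poinc}]
By symmetry we may assume $y\in\cW_+$, and it suffices to obtain a multiple of $\kappa$ in the exponent. Take $M$ from Lemma \ref{lem:compare}. Choose $\beta<\kappa$ small enough for that lemma, for Lemma \ref{lem:wells} and for Lemma \ref{lem:block} with length $M+1$.

Let $u$ have law $\pi$. We construct an independent path $w$ with $w(0)=y$, one unit interval at a time. Given $w(k)$, the next piece is drawn from $\mu(\,\cdot\,|\,u(k)=w(k),\ u(k+1)\in\cW_+)$. By Lemma \ref{lem:wells}(i), the law of $w|_{[0,k]}$ has density at most $(1-e^{-c/\e})^{-\ell}$ with respect to $\mu(\,\cdot\,|\,u(0)=y)$. On the other hand, given $u$ on $[k+M,\ell]$, the law of $u|_{[0,k]}$ has the density
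\[
\frac{\phi_0(y)\,K_M\big(u(k),u(k+M)\big)}{\phi_0(u(k))\,K_{k+M}\big(y,u(k+M)\big)}
\]
with respect to the same measure. Lemma \ref{lem:compare} hence implies the following statement for $0\le k\le\ell-M$. The law of the hybrid configuration
\[
h_k=\big(w|_{[0,k]},\,u|_{[k+M,\ell]}\big)
\]
has density at most $\Theta\,\one_{u(k)\in\cW_+}$ with respect to the corresponding marginal of $\pi$, where
\[
\Theta=\ell\,e^{2\kappa/\e}(1-e^{-c/\e})^{-\ell}.
\]

Let $G_k$ be the conditional expectation of $G$ under $\pi$ given the values outside $(k,k+M)$. Define $\tilde G_k$ in the same way, using $(k,k+M+1)$. Then $G_0(h_0)=G_0(u)$, while $G_{\ell-M}(h_{\ell-M})$ depends only on $w$. In addition, $\tilde G_k(h_k)=\tilde G_k(h_{k+1})$. We can therefore write $G(u)-G_{\ell-M}(h_{\ell-M})$ as
\[
(G-G_0)(u)+\sum_{k=0}^{\ell-M-1}\Big[(G_k-\tilde G_k)(h_k)+(\tilde G_k-G_{k+1})(h_{k+1})\Big].
\]
By the density bound, Jensen's inequality and Lemma \ref{lem:block}, each term with index $k$ has second moment at most
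\[
\Theta\,\E_\pi\big[\one_{u(k)\in\cW_+}(G-\tilde G_k)^2\big]\le\Theta\,e^{\kappa/\e}\,\E_\pi\norm{\nabla G}_{k,k+M+1}^2 .
\]
The first term obeys the same bound with $k=0$. Since $u$ and $w$ are independent, we conclude that
\[
\Var_\pi G\le\E\big[G(u)-G_{\ell-M}(h_{\ell-M})\big]^2\le6\ell(M+1)\,\Theta\,e^{\kappa/\e}\,\E_\pi\norm{\nabla G}_{0,\ell}^2 .\qedhere
\]
\end{proof}

\section{The phase field}
\label{sec:ph}

We now analyze the remainder in \eqref{eq:int:lin}, which is given by
\begin{equation}
\cR_x=\cL s_x-D(\partial_x^2-m^2)s_x .
\end{equation}
Fix a small $\delta>0$. In this section the constants $C$ do not depend on $\delta$, but the constants $c$ and the admissible range of $\e$ may. We introduce the events
\[
\Sigma_x=\{|Z_x|\le1\},\qquad
\cG_x(\ell)=\Sigma_x\cap\Big\{\min_\pm\ \max_{|y|\le\ell}|u(x+y)\mp\Phi(y)|\le\delta\Big\},\qquad\cG_x=\cG_x(2n).
\]
On $\Sigma_x$ the phase condition nearly holds at $x$, and on $\cG_x$ this is caused by an actual front. We write $\omega_x=\e^{-1/2}\chi'(Z_x)\one_{\cG_x}$ and define the local energy density
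\begin{equation}
\label{eq:ph:density}
\mathsf e_x(G)=\tfrac12E_*\,\omega_x\,\norm{\nabla G}_{x-n,x+n}^2+\delta\big(\e^{-1/2}\one_{\cG_x}+n^{-1}\big)\norm{\nabla G}_{x-3n,x+3n}^2 .
\end{equation}

\begin{prop}
\label{prp:key}
For every cylinder function $G$ we have
\begin{equation}
\label{eq:key:sum}
\int_\R\mathsf e_x(G)\,dx\le(1+C\delta)\norm{\nabla G}^2 .
\end{equation}
In addition, for $-\infty\le a\le x-4n$, with the convention $\E_{-\infty}=\E$, we have
\begin{align}
\big|\E_a[G\,\cL s_x]\big|&\le(1+C\delta)\,\e\sqrt{2m/E_*}\ \big(\E_a\mathsf e_x(G)\big)^{1/2},\label{eq:key:main}\\
\big|\E_a[G\,\cR_x]\big|&\le C\sqrt\delta\,\e\sqrt m\ \big(\E_a\mathsf e_x(G)\big)^{1/2}+m^{10}\big(\E_a(\E_{x+3n}G)^2\big)^{1/2}.\label{eq:key:rem}
\end{align}
\end{prop}

\subsection{Zeros of the phase condition}

We first show that spurious zeros are exponentially rarer than fronts.

\begin{lem}
\label{lem:bad}
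There is $c>0$ such that $\mu\big(\Sigma_0\setminus\cG_0(3n)\big)\le me^{-c/\e}$.
\end{lem}
\begin{proof}
Pick $\beta$ such that $d(1,z)\le2\beta$ implies $|z-1|\le\delta/2$. Pick $\delta_1\le\delta/2$ such that $|z-1|\le2\delta_1$ implies $z\in\cW_+$. By Lemma \ref{lem:down} there is $R$ such that $|u|\le R$ on $[-n,n]$ outside an event of probability $m^2$. If this bound holds, then $\Sigma_0$ implies
\begin{equation}
\label{eq:bad:constr}
\Big|\int_{-M}^Mu\,\Phi'\Big|\le M^{-1}+R\int_{|x|>M}\Phi'
\end{equation}
for each fixed $M$. Let $F_M$ be the closed set of $u\in C[-M,M]$ that satisfy \eqref{eq:bad:constr} and have uniform distance at least $\delta_1$ from both $\Phi$ and $-\Phi$.

We claim that the infimum in \eqref{eq:ldp} over $F_M$ exceeds $E_*$ for all large $M$. If not, there are $M_j\to\infty$ and $u_j\in F_{M_j}$ with rate at most $E_*+o(1)$. The rate dominates $2d_*(u_j(x))$, so these functions are uniformly bounded. A subsequence converges locally uniformly to a function $u$ with $\cH_{-\infty,\infty}(u)\le E_*$ and $\ip u{\Phi'}=0$.

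In particular $u$ has a zero $x_0$. On each side of $x_0$ its energy is at least $d_*(0)=E_*/2$, with equality only if $u=\pm\Phi(\cdot-x_0)$ on that side. The constraint $\ip u{\Phi'}=0$ forces the two choices of sign to agree and then forces $x_0=0$. Hence $u=\pm\Phi$. By lower semicontinuity, the energy of $u_j$ outside a large fixed interval is eventually small. The functions $u_j$ thus stay close to the wells there. This shows that they converge uniformly on $[-M_j,M_j]$, a contradiction.

Fix such an $M$ that also has $1-\Phi(M)\le\delta_1$. Then $\mu(F_M)\le me^{-c/\e}$. It remains to consider the event that $u$ is within $\delta_1$ of $\pm\Phi$ on $[-M,M]$. This forces $u$ to have a zero, so its probability is at most $e^{-(E_*-o(1))/\e}$ by \eqref{eq:ldp}. It also forces $u(\pm M)\in\cW$. We apply the Markov property in both directions together with Lemma \ref{lem:wells}(i). This shows that the conditional probability that $u$ is not within $\delta$ of $\pm\Phi$ on $[-3n,3n]$ is at most $6ne^{-c/\e}$.
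\end{proof}

\begin{lem}
\label{lem:count}
For every interval $J$ of length $2n$ we have
\begin{equation}
\label{eq:count}
\int_J\omega_x\,dx\le(1+C\delta)\frac2{E_*},\qquad\int_J\one_{\cG_x}\,dx\le C\sqrt\e,\qquad
\mu\Big(\bigcup_{x\in J}\cG_x\Big)\le\big(1+o(1)\big)mn .
\end{equation}
Consequently, $\E\,\omega_0\le(1+C\delta)m/E_*$ and $\mu(\cG_0)\le C\sqrt\e\,m$. In addition,
\begin{equation}
\label{eq:theta}
\theta:=n+m^{-1}\,\E\big[s_0-r(u(0))\big]^2=e^{o(1/\e)}.
\end{equation}
\end{lem}
\begin{proof}
Suppose that $\cG_x$ and $\cG_{x'}$ hold for two points in $J$. Then $|\Phi(x'-x)|\le2\delta$, so $|x'-x|\le C\delta$. On the interval $|y-x|\le C\delta$ we have $\sqrt\e\,|\partial_yZ_y|\ge E_*-C\delta$. The first two bounds follow by the change of variables $y\mapsto Z_y$, using $\int\chi'=2$.

If $\cG_x$ holds for some $x\in[0,2n]$, then $u(-C)$ and $u(2n+C)$ have opposite signs and modulus at least $\frac12$, provided that $x$ is at distance at least $C$ from the endpoints. By \eqref{eq:r:incr} and Lemma \ref{lem:kernel}(iii), this has probability at most $(1+o(1))mn$. The same argument gives the bound $Cm$ for the two remaining end pieces. The estimates for $\E\,\omega_0$ and $\mu(\cG_0)$ now follow from stationarity.

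Finally, if $s_0\ne\sign u(0)$, then $\Sigma_0$ occurs or $u$ has a zero in $[-n,n]$. In view of Lemma \ref{lem:bad} and \eqref{eq:ldp}, both events have probability at most $e^{o(1/\e)}m$. Together with Lemma \ref{lem:kernel}(iii), this gives \eqref{eq:theta}.
\end{proof}

\subsection{Bounds on the remainder}

A direct computation yields
\begin{equation}
\label{eq:R}
\cR_0=\chi''(Z_0)\Big[\norm\psi^2-E_*^{-1}\ip u{\psi'}^2\Big]+\chi'(Z_0)\,B+Dm^2s_0,
\end{equation}
in which
\[
B=\e^{-1/2}\big[(1-D)\ip u{\psi''}-\ip{V'(u)}\psi\big].
\]
The value of $D$ is chosen so that the first bracket in \eqref{eq:R} nearly vanishes at $u=\pm\Phi$. The next lemma explains the choice of $m$.

\begin{lem}
\label{lem:mean}
Let $\pi=\mu_{a,b}^{y,z}$ with $a\le-2n$, $b\ge2n$ and $y,z\in\R$. Then $\E_\pi\cR_0$ is negligible.
\end{lem}
\begin{proof}
Integration by parts in the direction $\psi$ gives $\E_\pi\cL s_0=0$. For $|x|\le1$, the Markov property and stationarity give
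\[
\E_\pi s_x=q_{b-a}(y,z)^{-1}\ \E\big[q_{x-n-a}(y,u(-n))\ s_0\ q_{b-x-n}(u(n),z)\big].
\]
We insert the approximation from Lemma \ref{lem:kernel}(ii) for the two kernels inside the expectation. By Lemma \ref{lem:kernel}(i), the error and its first two $x$-derivatives are negligible. Since $s_0$ and $r$ are odd under $u\mapsto-u$, only the two terms with exactly one factor $r(u(\pm n))$ survive. They are multiples of $e^{mx}$ and $e^{-mx}$, which are annihilated by $\partial_x^2-m^2$.
\end{proof}

\begin{lem}
\label{lem:convex}
Consider the setting of Lemma \ref{lem:mean} and suppose that $|y+1|\le\delta/2$ and $|z-1|\le\delta/2$. Let $\nu$ be the measure $\pi$ conditioned on $\cC=\Sigma_0\cap\{\max_{[a,b]}|u-\Phi|\le\delta\}$. Then
\[
\Var_\nu G\le C\e\,\E_\nu\norm{\nabla G}_{a,b}^2,\qquad\E_\nu\cR_0^2\le C\delta^2+C(\E_\nu\cR_0)^2 .
\]
\end{lem}
\begin{proof}
The measure $\tilde\nu\propto e^{-Z_0^2/2}\nu$ is comparable to $\nu$ within a factor $e^{1/2}$. It is the Gibbs measure on the convex set $\cC$ for the energy $\cH_{a,b}(u)+\frac12\ip u\psi^2$. By \eqref{eq:mr:coerc}, the Hessian of this energy on $\cC$ is bounded below by $C^{-1}\norm h^2$ for $h\in H_0^1(a,b)$. We apply the Brascamp--Lieb inequality \cite{BL76} on spaces of piecewise linear paths and let the mesh size tend to zero. This gives the first bound for $\tilde\nu$, and hence for $\nu$.

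The same argument applies to the functional $B$. On $\cC$ we have
\[
\norm{\nabla B}=\e^{-1/2}\norm{(1-D)\psi''-V''(u)\psi}\le C\delta\e^{-1/2},
\]
because $\cL_{\rm tw}\Phi'=0$. Hence $\Var_\nu B\le C\delta^2$. The first bracket in \eqref{eq:R} is $O(\delta)$ on $\cC$. Writing $\bar B=\E_\nu B$, we conclude that
\begin{equation}
\label{eq:convex:1}
\E_\nu\big[\cR_0-\bar B\chi'(Z_0)\big]^2\le C\delta^2 .
\end{equation}
In particular, $|\bar B|\,\E_\nu\chi'(Z_0)\le|\E_\nu\cR_0|+C\delta$.

The function $g=1-Z_0^2$ is concave and non-negative on $\cC$. By Pr\'ekopa's theorem, $t\mapsto\tilde\nu(g\ge t)$ is log-concave. It equals one at $t=0$ and is at most $\frac12$ at $t=2\E_{\tilde\nu}g$, so it decays exponentially on this scale. This gives $\E_{\tilde\nu}g^6\le C(\E_{\tilde\nu}g)^6\le C(\E_{\tilde\nu}g^3)^2$. In other words, $\E_\nu\chi'(Z_0)^2\le C(\E_\nu\chi'(Z_0))^2$. The second bound now follows from \eqref{eq:convex:1}.
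\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:key}]
The bound \eqref{eq:key:sum} follows from \eqref{eq:count} and Fubini's theorem. For the other two we may take $x=0$. Under $\E_a$, the law of $u|_{[-3n,3n]}$ has density at most three with respect to $\mu$, by Lemma \ref{lem:kernel}(ii). Up to a negligible error, this density is the sum of one and an odd function of $u$. Since $\omega_0$ is even, we retain the sharp bound $\E_a\omega_0\le(1+C\delta)m/E_*$.

Integration by parts gives
\[
\E_a[G\,\cL s_0]=-\e\,\E_a\big[\e^{-1/2}\chi'(Z_0)\ip{\nabla G}\psi\big].
\]
By Cauchy--Schwarz, the contribution of $\cG_0$ is at most
\[
\e\sqrt{E_*}\,(\E_a\omega_0)^{1/2}\big(\E_a[\omega_0\norm{\nabla G}_{-n,n}^2]\big)^{1/2}\le(1+C\delta)\,\e\sqrt{2m/E_*}\,\big(\E_a\mathsf e_0(G)\big)^{1/2}.
\]
By Lemma \ref{lem:bad}, the contribution of $\Sigma_0\setminus\cG_0$ is at most $\sqrt m\,e^{-c/\e}(\E_a\mathsf e_0(G))^{1/2}$. This proves \eqref{eq:key:main}.

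We turn to \eqref{eq:key:rem}. Formula \eqref{eq:R} shows that
\[
|\cR_0|\le C\e^{-1/2}\big(1+\max_{[-n,n]}|u|\big)^C\one_{\Sigma_0}+m^2 .
\]
By Lemmas \ref{lem:down} and \ref{lem:bad} there is hence $c_1>0$ with
\begin{equation}
\label{eq:key:bad}
\E_a\big[(|\cR_0|+\cR_0^2)\,\one_{\cG_0(3n)^c}\big]\le me^{-3c_1/\e}.
\end{equation}
Choose $\beta$ so that Proposition \ref{prp:poinc} holds with $\kappa=c_1$ and so that $\cW_+\subset[1-\frac\delta2,1+\frac\delta2]$.

Let $\mathsf a$ be the smallest integer in $[-3n,-2n]$ with $u(\mathsf a)\in\cW$, and let $\mathsf b$ be the largest integer in $[2n,3n]$ with $u(\mathsf b)\in\cW$. The event $\Omega_0$ that both exist has a complement of negligible probability, by Lemma \ref{lem:wells}(ii). The event $\{\mathsf a=i,\mathsf b=j\}$ is determined by the values outside $(i,j)$. Given $\mathsf a$, $\mathsf b$ and these values, the law of $u$ on $[\mathsf a,\mathsf b]$ is therefore $\pi=\mu_{\mathsf a,\mathsf b}^{u(\mathsf a),u(\mathsf b)}$.

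If $u(\mathsf a)$ and $u(\mathsf b)$ lie in different wells, we define $\cC$ and $\nu$ as in Lemma \ref{lem:convex}, with $-\Phi$ in place of $\Phi$ if needed. We then write $\bar\cR=\E_\nu\cR_0$. If they lie in the same well, we set $\cC=\emptyset$ and $\bar\cR=0$. On $\Omega_0$ we have $\cG_0(3n)\subset\cC\subset\cG_0$. Introducing
\[
g=\bar\cR\,\one_\cC+\cR_0\,\one_{\cC^c},
\]
we obtain the decomposition
\begin{equation}
\label{eq:key:split}
\begin{aligned}
\E_a[G\cR_0]={}&\E_a\big[\one_{\Omega_0}\pi(\cC)\Cov_\nu(G,\cR_0)\big]+\E_a\big[\one_{\Omega_0}\Cov_\pi(G,g)\big]\\
&+\E_a\big[G\,(\one_{\Omega_0}\E_\pi\cR_0+\one_{\Omega_0^c}\cR_0)\big].
\end{aligned}
\end{equation}
Note that $|\bar\cR|\le C\e^{-1/2}$ and $\pi(\cC)|\bar\cR|\le|\E_\pi\cR_0|+\E_\pi|\cR_0\one_{\cC^c}|$. Lemma \ref{lem:mean} and \eqref{eq:key:bad} hence give
\begin{equation}
\label{eq:key:g}
\E_a\big[\one_{\Omega_0}\pi(\cC)\bar\cR^2\big]\le\E_a[\one_{\Omega_0}g^2]\le me^{-2c_1/\e}.
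\end{equation}

We estimate the first term in \eqref{eq:key:split} using Lemma \ref{lem:convex}, \eqref{eq:key:g} and $\mu(\cG_0)\le C\sqrt\e\,m$. It is at most
\[
\big(C\delta^2\sqrt\e\,m\big)^{1/2}\big(C\e\,\E_a[\one_{\cG_0}\norm{\nabla G}_{-3n,3n}^2]\big)^{1/2}\le C\sqrt\delta\,\e\sqrt m\,\big(\E_a\mathsf e_0(G)\big)^{1/2}.
\]
By Proposition \ref{prp:poinc} and \eqref{eq:key:g}, the second term is at most
\[
\big(me^{-2c_1/\e}\big)^{1/2}\big(Cn^2e^{c_1/\e}\,\E_a\norm{\nabla G}_{-3n,3n}^2\big)^{1/2},
\]
which is exponentially smaller than the previous bound. In the third term, the factor that multiplies $G$ is $\cF_{3n}$-measurable and has a negligible $L^2$-norm.
\end{proof}

\section{The scaling limit}
\label{sec:lim}

In this section we prove Theorem \ref{thm:lim} and Corollary \ref{cor:pattern}. We write $\norm\cdot_\mu$ for the norm of $L^2(\mu)$ and $\norm{\nabla G}_\mu^2=\E\norm{\nabla G}^2$. For $\varphi\in C_c^\infty(\R)$ we introduce
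\[
M_\varphi=\int\varphi(x)\,s_{x/m}\,dx .
\]
These functions and their products lie in the domain of $\cL$, by approximation with cylinder functions.

We integrate the bounds of Proposition \ref{prp:key} against $m\varphi(mx)$, with $a=-\infty$. Using \eqref{eq:key:sum} and the fact that $\delta$ is arbitrary, we find
\begin{align}
\big|\E[G\,\cL M_\varphi]\big|&\le C\e m\,\norm\varphi\,\norm{\nabla G}_\mu,\label{eq:lim:1}\\
\big|\E\big[G\,(\Lambda^{-1}\cL M_\varphi-M_{\varphi''-\varphi})\big]\big|&\le o(1)\,\big[m^{-1}\norm{\nabla G}_\mu+\norm G_\mu\big].\label{eq:lim:2}
\end{align}
The factor $o(1)$ depends on $\varphi$ but not on $G$. Both bounds extend by density to the domain of the Dirichlet form. The choice $G=M_\varphi$ in \eqref{eq:lim:1} gives
\begin{equation}
\label{eq:lim:3}
\norm{\nabla M_\varphi}_\mu\le Cm\norm\varphi .
\end{equation}

\begin{lem}
\label{lem:static}
The three variables $U_\sigma(t,x)$, $\sign U_\sigma(t,x)$ and $S_\sigma(t,x)$ differ by $o(1)$ in $L^p$, for every $p<\infty$. The finite-dimensional distributions of $S_\sigma(0,\cdot)$ converge to those of the telegraph process. In addition,
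\[
\E\big|S_\sigma(t,x)-S_\sigma(t',x')\big|^2\le C|x-x'|+C|t-t'|^{1/2}+o(1),
\]
uniformly in all four variables.
\end{lem}
\begin{proof}
The first claim follows from \eqref{eq:mr:simon}, Lemma \ref{lem:down}, Lemma \ref{lem:kernel}(iii) and \eqref{eq:theta}. The second claim follows from Lemma \ref{lem:kernel}(ii) and (iii). The spatial increment bound follows from \eqref{eq:r:incr} and \eqref{eq:theta}.

Reversibility and \eqref{eq:lim:3} give
\[
\E\big|M_\varphi(U(t/\Lambda))-M_\varphi(U(t'/\Lambda))\big|^2\le2\e\Lambda^{-1}|t-t'|\,\norm{\nabla M_\varphi}_\mu^2\le C|t-t'|\,\norm\varphi^2 .
\]
It remains to take for $\varphi$ a mollifier of width $|t-t'|^{1/2}$ around $x$.
\end{proof}

For $\mathbf x\in\R^k$, we write $\cQ_{t,\mathbf x}$ for the functional \eqref{eq:mr:dual} that belongs to the points $(t,x_1),\ldots,(t,x_k)$.

\begin{lem}
\label{lem:onestep}
For all $t\ge0$ and $\mathbf x\in\R^k$ we have
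\[
\E\,\Big|\,\E\Big[\prod_iS_\sigma(t,x_i)\,\Big|\,U(0)\Big]-\cQ_{t,\mathbf x}\big(S_\sigma(0,\cdot)\big)\Big|\to0 .
\]
\end{lem}
\begin{proof}
Let $G$ be any measurable function with $|G|\le1$, which may depend on $\sigma$. Write $G_t=P_{t/\Lambda}G$. For $k\ge0$ we define
\[
c^k_\sigma(t,\mathbf x)=\E\Big[G(U(0))\prod_{i=1}^kS_\sigma(t,x_i)\Big]=\E\Big[G_t\prod_{i=1}^ks_{x_i/m}\Big].
\]
By Lemma \ref{lem:static}, every sequence $\sigma\downarrow0$ has a subsequence along which all these functions converge locally uniformly. The limits $c^k$ are bounded, continuous and symmetric. If two coordinates coincide, then $c^k$ equals $c^{k-2}$ evaluated at the remaining coordinates.

Pick $\varphi_1,\ldots,\varphi_k\in C_c^\infty(\R)$ with disjoint supports and write $F_i=\prod_{j\ne i}M_{\varphi_j}$. Since $mn\to0$, the gradients $\nabla M_{\varphi_i}$ have disjoint supports as well. Hence
\[
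\frac d{dt}\,\E\Big[G_t\prod_iM_{\varphi_i}\Big]=\sum_i\E\big[G_tF_i\ \Lambda^{-1}\cL M_{\varphi_i}\big].
\]
The spectral theorem gives $\e\norm{\nabla G_t}_\mu^2\le\Lambda/t$. In view of \eqref{eq:lim:3}, this implies $\norm{\nabla(G_tF_i)}_\mu\le Cm(1+t^{-1/2})$. We may therefore apply \eqref{eq:lim:2} to $G_tF_i$ and pass to the limit. This shows that
\[
\partial_tc^k=\Delta c^k-kc^k
\]
in the sense of distributions on $\{t>0,\ x_1<\ldots<x_k\}$. In particular, $c^k$ is smooth there.

We now run $k$ independent Brownian motions backwards from $(t,\mathbf x)$, until two of them meet or time zero is reached. It\^o's formula and induction on $k$ give
\[
c^k(t,\mathbf x)=\mathbf E\Big[\exp\Big(-\int_0^t|\cA_{t'}|\,dt'\Big)\,c^{|\cA_0|}(0,\cA_0)\Big].
\]
By dominated convergence, the right-hand side is the limit of $\E[G(U(0))\,\cQ_{t,\mathbf x}(S_\sigma(0,\cdot))]$. The lemma follows by taking for $G$ the sign of the difference in the statement.
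\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lim}]
By Lemma \ref{lem:static}, it suffices to prove (i) with $S_\sigma$ in place of both $U_\sigma$ and $\sign U_\sigma$. We use induction on the number of distinct positive times. The Markov property, stationarity and Lemma \ref{lem:onestep} allow us to replace the product at the last time by $\cQ_{t,\mathbf x}$ evaluated at the preceding time, where $t$ is the time difference. The error is $o(1)$ in $L^1$. This expression is an average of products at the preceding time, so the induction hypothesis and dominated convergence apply. The result is \eqref{eq:mr:dual}, by the Markov property of $\cA$.

Item (ii) follows from (i) and Lemma \ref{lem:static}, since the law of a vector of signs is determined by its moments.

For (iii) it remains to show that $t\mapsto M_\varphi(U(t/\Lambda))$ is tight in $C[0,T]$ for each $\varphi$ and $T$. The Lyons--Zheng decomposition \cite{LZ88} writes its increments in terms of a forward and a backward martingale. Both have quadratic variation $2E_*\int m^{-2}\norm{\nabla M_\varphi}^2dt$. By stationarity, it suffices to prove that $m^{-2}\norm{\nabla M_\varphi}^2$ is uniformly integrable as $\sigma\downarrow0$.

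Cover the support of $\varphi(m\,\cdot)$ by $O(1/(mn))$ consecutive intervals of length $2n$, with union $J$. Let $N$ be the number of these intervals that contain a point $x$ at which $\cG_x$ holds. By \eqref{eq:count} we have
\[
m^{-2}\norm{\nabla M_\varphi}^2\le CN+C\e^{-1}n\int_J\one_{\Sigma_x\setminus\cG_x}\,dx .
\]
The last term tends to zero in $L^1$ by Lemma \ref{lem:bad}. Each interval contributes to $N$ with probability at most $2mn$. By Lemma \ref{lem:kernel}(ii), two intervals at distance at least $5n$ both contribute with probability at most $3(2mn)^2$. Hence $\E N^2\le C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pattern}]
By Lemma \ref{lem:static}, the moments of the integral that defines $\Omega_L$ converge to those of the same integral for the telegraph process. The latter is smaller than $1/L$ with positive probability, so $\liminf\mu(\Omega_L)>0$. Theorem \ref{thm:lim}(i) hence remains valid after conditioning on $\Omega_L$. The points of $\cA_0$ lie among $k$ Gaussian variables with positive variances. It follows that $\cQ(\sign U_\sigma(0,\cdot))-\cQ(S_0)$ tends to zero as $L\to\infty$, uniformly on $\Omega_L$.
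\end{proof}

\section{The spectral gap}
\label{sec:gap}

In this section we prove Theorem \ref{thm:gap}. We reveal the configuration from left to right, in blocks of length
\[
\ell=\lceil n\theta\rceil,
\]
where $\theta$ is defined in \eqref{eq:theta}. Note that $\ell=e^{o(1/\e)}$, and that $m\ell$, $n/\ell$ and $\theta/\ell$ all tend to zero.

\subsection{Setup}

Fix a cylinder function $G$ and write $G_a=\E_aG$. For a family $(X_a)_{a\in\R}$ of random variables, we introduce the averaged norm
\[
\norm X_{\rm av}^2=\ell^{-1}\int_\R\E X_a^2\,da .
\]
The function $a\mapsto\E G_a^2$ increases from $(\E G)^2$ to $\E G^2$. For $h\ge0$ we therefore have
\begin{equation}
\label{eq:gap:var}
\norm{G_{a+h}-G_a}_{\rm av}^2=\frac h\ell\,\Var_\mu G .
\end{equation}
Throughout we write $b=a+\ell$ and
\[
\Delta_a=G_b-G_a,\qquad\xi_a=r(u(b))-e^{-m\ell}r(u(a)),\qquad v_a=\E_a\xi_a^2,\qquad\alpha_a=\E_a[\Delta_a\xi_a].
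\]
By Lemma \ref{lem:kernel} and parity, $\E_ar(u(b))^2-1$ is negligible. Since $r^2\le1+2mn$, we obtain the uniform bound
\begin{equation}
\label{eq:gap:v}
v_a=\E_ar(u(b))^2-e^{-2m\ell}r(u(a))^2\ge\big(2-o(1)\big)m\ell .
\end{equation}

We decompose $\Delta_a=v_a^{-1}\alpha_a\xi_a+\Delta_a^\perp$. The first part records whether the phase changes inside the block. Under $\E_a$, the second part is orthogonal to $1$ and to $r(u(b))$. By \eqref{eq:gap:var} we have
\begin{equation}
\label{eq:gap:split}
\Var_\mu G=\norm{v^{-1/2}\alpha}_{\rm av}^2+\norm{\Delta^\perp}_{\rm av}^2 .
\end{equation}
All factors $o(1)$ below are independent of $G$.

\subsection{Fast and slow contributions}

\begin{lem}
\label{lem:fast}
We have $\norm{\Delta^\perp}_{\rm av}\le o(1)\big[m^{-1}\norm{\nabla G}_\mu+(\Var_\mu G)^{1/2}\big]$.
\end{lem}
\begin{proof}
Apply Proposition \ref{prp:poinc} with $\kappa=E_*/2$, and write $C_k$ for the resulting Poincar\'e constant at length $\ell+n+k$. Let $\tau$ be the first integer $k\ge1$ with $u(b+n+k)\in\cW$. By Lemma \ref{lem:wells}(ii) we have $\mu(\tau=k\,|\,\cF_{b+n})\le p_k$, where $p_k=1$ for $k\le n$ and $p_k=e^{-c\sqrt\e\,k}$ for $k>n$.

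Let $\Pi_kG$ be the conditional expectation of $G$ given the values outside $(a,b+n+k)$. We introduce
\[
G'=\sum_k\one_{\tau=k}\,\Pi_kG,\qquad X_a=\E_{b+n}[G-G'].
\]
The conditional Cauchy--Schwarz inequality and Proposition \ref{prp:poinc} give
\[
\norm{X_a}_\mu\le\sum_k\big(p_kC_k\,\E\norm{\nabla G}_{a,b+n+k}^2\big)^{1/2}.
\]
Integrating over $a$ with Minkowski's inequality, we find
\begin{equation}
\label{eq:fast:X}
\norm X_{\rm av}\le\sum_k\Big(p_kC_k\,\frac{\ell+n+k}\ell\Big)^{1/2}\norm{\nabla G}_\mu\le e^{E_*/(2\e)}\norm{\nabla G}_\mu .
\end{equation}

The function $G'$ does not depend on the values of $u$ in $(a,b+n)$. By the Markov property, the variable
\[
h_a=\E_{b+n}G'-G_a=G_{b+n}-G_a-X_a
\]
hence depends only on $\cF_a$ and $u(b+n)$. We compute $\E_bh_a$ by integrating against $q_n(u(b),\cdot)\phi_0^2$ and apply Lemma \ref{lem:kernel}(ii). The result is an $\cF_a$-measurable combination of $1$ and $r(u(b))$, plus an error. Since $q_{\ell+n}\ge e^{-C/\e}$, this error is at most $m\,\E_a|h_a|$.

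Now $\Delta_a=\E_bX_a+\E_bh_a$, and $\Delta_a^\perp$ is the residual of $\Delta_a$ after projection onto $1$ and $r(u(b))$. It follows that
\[
\norm{\Delta^\perp}_{\rm av}\le\norm X_{\rm av}+m\norm h_{\rm av}\le2\norm X_{\rm av}+m\norm{G_{b+n}-G_a}_{\rm av}.
\]
The claim follows from \eqref{eq:fast:X} and \eqref{eq:gap:var}.
\end{proof}

\begin{lem}
\label{lem:slow}
We have $\norm{v^{-1/2}\alpha}_{\rm av}\le\big(1+o(1)\big)\sqrt{E_*}\,m^{-1}\norm{\nabla G}_\mu+o(1)(\Var_\mu G)^{1/2}$.
\end{lem}
\begin{proof}
Write $a'=a+4n$. For $x\ge a'$ we define
\[
c_a(x)=\E_a[(G-G_a)s_x],\qquad j_a(x)=c_a''(x)-m^2c_a(x)=D^{-1}\E_a\big[(G-G_a)(\cL s_x-\cR_x)\big].
\]
Both functions are bounded in $x$. Since $G_a$ is a constant under $\E_a$, Proposition \ref{prp:key} gives
\begin{equation}
\label{eq:slow:j}
|j_a(x)|\le(1+C\sqrt\delta)\sqrt{2mE_*}\,\big(\E_a\mathsf e_x(G)\big)^{1/2}+m^9\big(\E_a(G_{x+3n}-G_a)^2\big)^{1/2}.
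\end{equation}
Solving the equation for $c_a$ on the half-line yields
\[
c_a(b)=e^{-m(b-a')}c_a(a')-\int_{a'}^\infty\frac{\sinh\big(m(x\wedge b-a')\big)}m\,e^{-m(x\vee b-a')}\,j_a(x)\,dx .
\]
The kernel in this integral is at most $(1+o(1))\,\ell\,e^{-m(x-a)}$. Hence
\begin{equation}
\label{eq:slow:three}
|\alpha_a|\le|\alpha_a-c_a(b)|+|c_a(a')|+\big(1+o(1)\big)I_a,\qquad I_a=\ell\int_{a'}^\infty e^{-m(x-a)}|j_a(x)|\,dx .
\end{equation}
We treat these three terms in turn.

First, we have $\alpha_a-c_a(b)=\E_a[(G_{b+n}-G_a)(r(u(b))-s_b)]$. The bounds $q_x\le3$, \eqref{eq:theta} and \eqref{eq:gap:v} give
\[
v_a^{-1}|\alpha_a-c_a(b)|^2\le\frac{3\theta}\ell\,\E_a(G_{b+n}-G_a)^2 .
\]
By \eqref{eq:gap:var}, this term contributes $o(1)(\Var_\mu G)^{1/2}$.

Second, the martingale property of $e^{mx}r(u(x))$ shows that the variance of $r(u(a'))$ under $\E_a$ is at most $e^{2m\ell}v_a$. The variance of $s_{a'}$ is hence at most $Cv_a+Cm\theta\le Cv_a$. This gives
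\[
v_a^{-1}c_a(a')^2\le C\,\E_a(G_{a+5n}-G_a)^2 .
\]
Since $n/\ell\to0$, this term also contributes $o(1)(\Var_\mu G)^{1/2}$.

Third, Cauchy--Schwarz and \eqref{eq:gap:v} give
\[
\norm{v^{-1/2}I}_{\rm av}^2\le\frac{1+o(1)}{2m^2}\iint_{x\ge a'}e^{-m(x-a)}\,\E j_a(x)^2\,dx\,da .
\]
We insert \eqref{eq:slow:j} and use Minkowski's inequality. By \eqref{eq:key:sum}, the first part of \eqref{eq:slow:j} leads to the square root of
\[
\frac{1+C\sqrt\delta}{2m^2}\cdot2mE_*\cdot\frac1m\int_\R\E\,\mathsf e_x(G)\,dx\le(1+C\sqrt\delta)\,\frac{E_*}{m^2}\,\norm{\nabla G}_\mu^2 .
\]
By \eqref{eq:gap:var}, the second part leads to the square root of
\[
m^{16}\int_0^\infty e^{-mh}(h+3n)\,dh\ \Var_\mu G=o(1)\Var_\mu G .
\]
The lemma follows because $\delta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
We substitute Lemmas \ref{lem:fast} and \ref{lem:slow} into \eqref{eq:gap:split} and absorb the variance terms on the left. This gives
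\[
\Var_\mu G\le\big(1+o(1)\big)\frac{E_*}{m^2}\,\norm{\nabla G}_\mu^2=\big(1+o(1)\big)\Lambda^{-1}\,\e\norm{\nabla G}_\mu^2,
\]
uniformly over cylinder functions. Hence $\liminf\gamma_\sigma/\Lambda\ge1$.

Conversely, the left-hand side of \eqref{eq:mr:erfc} is at most $e^{-\gamma_\sigma t/\Lambda}\,\E u(0)^2$, and $\E u(0)^2\to1$. For every $t>0$ we therefore have
\[
\limsup\gamma_\sigma/\Lambda\le-t^{-1}\log\mathrm{erfc}(\sqrt t).
\]
The right-hand side tends to one as $t\to\infty$.
\end{proof}

\end{document}
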